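\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\calN}{\mathcal N}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wti}{\widetilde}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{cor}[lm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfx}[lm]{Definition}
\newtheorem{rem}[lm]{Remark}

\begin{document}

\title[Universally irreducible subvarieties of $\calM_g$]{Universally irreducible subvarieties\\ of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for fixed $c$ and large $g$, the preimage in Teichm\"uller space of any subvariety of $\calM_g$ of codimension at most $c$ has finitely many irreducible components. Equivalently, every irreducible such subvariety has monodromy of finite index in the mapping class group. Nothing is assumed about its equations or singularities. This answers, in small codimension, a question of Mondello and Salvati Manni. For irreducible complete intersections the codimension can be as large as $g/9$. The proof rests on a vanishing theorem for the cohomology of mapping class groups with coefficients in $L^1$-spaces.
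\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The moduli space $\calM_g$ of smooth complex curves of genus $g\geq3$ is the quotient of the Teichm\"uller space $\calT_g$ by the mapping class group $\Mod_g$. A finite-index subgroup $\Gamma$ gives a finite cover $\calM_g(\Gamma):=\calT_g/\Gamma$. Sections of powers of the Hodge line bundle on this cover lift to holomorphic functions on $\calT_g$, the \emph{Teichm\"uller modular forms}. One would like to know how such a function factors and, more generally, into how many pieces a subvariety breaks when it is lifted to $\calT_g$.

\begin{dfx}[Absolute and universal irreducibility]
Call $Z\subset\calM_g(\Gamma)$ \emph{absolutely irreducible} if it stays irreducible in all finite \'etale covers, and \emph{universally irreducible} if its preimage $\wti Z\subset\calT_g$ is irreducible.
\end{dfx}

In Siegel moduli spaces, Mondello and Salvati Manni \cite{MS} proved that the two notions agree for complete intersections of codimension at most $g-2$. They asked where else this happens, and singled out $\calM_g$ \cite[Section 6, question (4)]{MS}. Their proof uses an arithmeticity criterion for groups containing transvections. The direct analogue of that criterion fails in $\Mod_g$, where suitable powers of all Dehn twists generate a subgroup of infinite index \cite{Fu}.

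The problem concerns the fundamental group of the smooth locus $Z_{\rm sm}$. The usual Lefschetz theorems do not control it, and Nori's weak Lefschetz theorem \cite{No} requires a positive normal bundle. Finite index has been proved for particular families, such as curves in toric surfaces \cite{Sa} and strata of Abelian differentials \cite{CS}. For arbitrary divisors, the results we know concern only the action on homology; see for instance \cite{LW}.

\subsection{Setting and conventions}

Subvarieties are closed and algebraic. Covers, smooth loci and fundamental groups are those of orbifolds. The \emph{monodromy group} of an irreducible $Z\subset\calM_g(\Gamma)$ is the image of $\pi_1(Z_{\rm sm})\to\Gamma$. Its cosets correspond to the irreducible components of $\wti Z$ \cite[Section 2]{MS}.

Surfaces are compact and oriented, $\Sigma_g$ has genus $g$ and one boundary component, and $\bs$ is the boundary connected sum. We write $G_Y$ for the mapping class group of $Y$ relative to its boundary, and also for its image in the group of a larger surface. We put $G_g:=G_{\Sigma_g}$ and denote by $T_c$ the Dehn twist about $c$. See \cite{FM} for standard facts.

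\subsection{Main results}

\begin{mthm}\label{A}
For every $c$ there is $g_0(c)$ such that, for $g\geq g_0(c)$, every irreducible subvariety $Z\subset\calM_g(\Gamma)$ of codimension at most $c$ has monodromy of finite index in $\Mod_g$. Equivalently, $\wti Z$ has finitely many irreducible components.
\end{mthm}

Here $g_0(c)$ does not depend on $\Gamma$ or $Z$. The hyperelliptic locus shows that $g_0(c)\geq c+3$.

\begin{mcor}\label{B}
For $g\geq g_0(c)$, absolutely irreducible subvarieties of $\calM_g(\Gamma)$ of codimension at most $c$ are universally irreducible. For $g\geq g_0(1)$, every non-zero Teichm\"uller modular form is, up to a unit, a finite product of irreducible analytic functions on $\calT_g$.
\end{mcor}

Our proof gives no explicit $g_0(c)$. For complete intersections we obtain a linear range, as in \cite{MS}.

\begin{mthm}\label{C}
Let $g$ be large and $c\leq g/9$. If an irreducible $Z\subset\calM_g(\Gamma)$ of codimension $c$ is the common zero set of $c$ modular forms, then its monodromy has finite index.
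\end{mthm}

The link with cohomology is the following. If $\Omega$ is the set of components of $\wti Z$, then the class of $Z$ lifts to a class with coefficients in $\ell^1(\Omega)$. We show that the class of $Z$ is non-zero (Proposition \ref{prop:class}), whereas the next theorem makes the lift vanish when $\Omega$ is infinite. An \emph{$L^1$-module} is a real $L^1$-space with an action by order-preserving linear isometries.

\begin{mthm}\label{D}
For every $k$, all sufficiently large $g$ and every $L^1$-module $M$ of $G_g$, the natural map
\[
H^q(G_g,\RR)\otimes M^{G_g}\longrightarrow H^q(G_g,M)
\]
is an isomorphism for $q\leq k$.
\end{mthm}

For lattices in simple Lie groups, the analogue of Theorem \ref{D} below the rank is due to Bader, Bader, Bader and Sauer \cite{BBBS}; see also \cite{BS}. Here there is no ambient Lie group, and we use families of arcs instead.

As a tool we need a quantitative form of property (T) for $G_g$ in large genus (Proposition \ref{prop:gap}). We know of no published proof (compare \cite{Nw} for quotients), so we give one. Several devices are borrowed: the positivity of the commuting terms in the square of a Laplacian \cite{KKN}, angles between invariant subspaces in Garland's method \cite{DJ}, the Mazur map \cite{BFGM}, and ultraproducts as a way to obtain closed ranges \cite{BS}. Lemma \ref{lm:local} is in the spirit of the fixed point theorem of \cite{BGM}.

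\subsection{Structure of the paper}

Section \ref{sec:top} contains the topology of surfaces that we need. In Sections \ref{sec:almost} and \ref{sec:gap} we show that the invariant projections of subsurfaces with a large overlap almost commute. Section \ref{sec:L1} transfers this to $L^1$-spaces. Theorem \ref{D} is proved in Section \ref{sec:van}, and the geometric results in Section \ref{sec:geo}.

\section{Handles, bands and arcs}\label{sec:top}

\subsection{Chains and word length}

Embed a finite graph of valence at most three in a surface, and insert a handle at each vertex. A neighbourhood of an edge, with its two handles, is a copy of $\Sigma_2$, which we call a \emph{bond}. Fix a finite symmetric generating set of $G_2$ and call its copies in the bonds \emph{generators}. Generators of disjoint edges commute. A neighbourhood of a subtree with $n\geq2$ vertices is a copy of $\Sigma_n$, and its generators generate $G_n$. We use the same letter for the subtree and for this surface, which we call a \emph{chain} if the subtree is a path.

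Our estimates depend on a large integer $m$. A quantity is \emph{moderate} if it is $O(m^C)$ and \emph{negligible} if it is $O(e^{-\ep m})$. The constants $C,\ep>0$ depend only on the data declared fixed and on the constants in the hypotheses. A mapping class of a chain is moderate if its word length is.

\begin{rem}[Moving handles]\label{rem:move}
Exchanging the two handles of a bond, rotating one, and pushing one through the other are words of bounded length. So moving a handle along a path that passes by or through $n$ others costs $O(n)$ letters. We use this in two ways.

(a) A tree of moderate genus can be straightened into a chain, so that the generators of each are moderate with respect to the other. Two disjoint subtrees, each attached by one edge, can be made into adjacent subchains.

(b) Fix a surface with one boundary component and finitely many discs in it, and insert a chain of moderate genus in each disc. Joining the discs by fixed arcs, we view the result as a chain. Transferring handles between discs along a fixed arc is a moderate change of coordinates. Every fixed mapping class of the complement of the discs is moderate too. Indeed, up to a class supported away from the discs and arcs, it is a product of boundedly many pushes and rotations of discs, which can be performed one handle at a time.
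\end{rem}

\subsection{Bands}

Let $Y'$ be obtained from a connected surface $Y$ of genus at least $3$ by attaching a band with co-core $\alpha$. A \emph{crossing curve} is a simple closed curve that meets $\alpha$ once and meets $Y$ in a non-separating arc. All crossing curves are equivalent under $G_Y$. Two arcs with the endpoints of $\alpha$ are \emph{adjacent} if their interiors are disjoint, their union does not separate $Y'$, and one is to the left of the other at both ends.

\begin{lm}[Adding a band]\label{lm:band}
Every adjacent pair is equivalent under $G_{Y'}$ to $\{\alpha,T_cT_{c'}^{-1}\alpha\}$ for some crossing curves $c,c'$. The group $G_{Y'}$ is generated by $G_Y$ and $T_c$.
\end{lm}
\begin{proof}
Choose $c,c'$ disjoint, with $Y\setminus(c\cup c')$ connected. The arc $T_cT_{c'}^{-1}\alpha$ turns in opposite directions around $c$ and $c'$, and is adjacent to $\alpha$. Adjacent pairs are the edges of the ordered arc complex. This complex is connected, $G_{Y'}$ is transitive on its vertices and edges, and the stabilizer of $\alpha$ is $G_Y$ \cite[Section 2]{Wa}.
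\end{proof}

\subsection{Filling systems}

Let $X=\Sigma_h$ and let $I\subset\partial X$ be an open interval. Arcs in $X$ will have two distinct endpoints in $I$, called \emph{feet}, and are taken up to isotopy fixing the feet. A \emph{filling system} is a finite set of disjoint arcs that cuts $X$ into discs.

\begin{lm}[Families of filling systems]\label{lm:family}
For every $k$ there are a $k$-connected simplicial complex $\calN$ with a free cocompact action of $G_X$, and an equivariant assignment of a filling system $\sigma_v$ to each vertex $v$, such that
\begin{itemize}
\item[(i)] the systems at the vertices of a simplex are mutually disjoint;
\item[(ii)] systems at vertices in different orbits have no common foot.
\end{itemize}
The number of orbits of vertices can be taken arbitrarily large, and any given filling system with $2h$ arcs can be required to occur.
\end{lm}
\begin{proof}
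Write $\partial X=\RR/\mathbb Z$ and $I=\partial X\setminus\{0\}$. Thicken a weighted filling system into bands of the given widths, whose ends tile $\partial X$. The bands are foliated by arcs, which we call leaves. Up to isotopy fixing $\partial X$, these structures form a space $\mathcal S$. Rotation of the boundary makes $\mathcal S$ a principal $\RR$-bundle over the space of weighted filling systems of the once-punctured surface, which is a Teichm\"uller space \cite[Section 1]{Ha}. So $\mathcal S$ is contractible.

Choose a $k$-connected free cocompact $G_X$-complex with simplicial quotient, and an equivariant map $p$ from it to $\mathcal S$. By cocompactness there is $w>0$ such that, at every point of the image, the bands of width at least $w$ fill $X$. There are at most $6h$ of them. Edgewise subdivision gives complexes $\calN$ of arbitrarily small mesh and bounded valence.

Treat the orbits of vertices one at a time. At a vertex $v$, choose a leaf in the middle third of each band of $p(v)$ of width at least $w$. We require its feet to be new, and at distance more than $4\eta$ from $0$ and from the feet already chosen at adjacent vertices. This is possible for an $\eta>0$ that depends only on $w$, $h$ and the valence. If the mesh is small, all arcs chosen at the vertices of a simplex become leaves of a single $p(v)$ after their feet are moved by less than $\eta$. Hence they are disjoint.

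Finally, after reparametrizing $I$, a given system with $2h$ arcs consists of the middle leaves of a point of $\mathcal S$. We let $p$ send the first vertex to that point.
\end{proof}

\section{Almost fixed vectors}\label{sec:almost}

In this section $V$ is a unitary representation of the mapping class group of a chain of moderate genus. Finitely supported probability measures on the group act on $V$ as contractions, and we call one moderate if its support is. We write $\approx$ for equality up to a negligible error.

We call $\xi\in V$ a \emph{point} if each generator moves it by a moderate amount; there is no bound on $\|\xi\|$. A moderate measure sends a point to a point at moderate distance. A vector is \emph{almost fixed} by $G_Y$ if the generators of $Y$, and hence all moderate words in them, move it by a negligible amount.

\subsection{Gates}\label{ssc:gates}

Fix $X$ and $I$ as above, and a surface $F_0$ with one boundary component glued to $X$ along $I$. A \emph{track} is a non-separating band in $F_0$ joining neighbourhoods of two points of $I$. Fix finitely many disjoint tracks. Divide each of them lengthwise into $m+2$ strips and insert $512$ handles in every strip. We call the resulting strips \emph{layers} $L_0,\dots,L_{m+1}$. Insert also at least $1024(m+2)$, but moderately many, spare handles in fixed discs off the tracks. Call the resulting surface $F$.

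Let $\beta\subset X$ be a fixed arc whose feet are the ends of a track. This track and a neighbourhood of $\beta$ form a \emph{tube}, divided into annuli with handles $\hat L_j\supset L_j$. We identify all $\hat L_j$ with one model and fix a crossing curve $c_j$ in it. The generators of $F\cup\beta$ will be those of $F$ together with $T_{c_0}$. A word of bounded length in $G_{L_{j-1}\cup L_j}$ carries $c_j$ to $c_{j-1}$. So, by Lemma \ref{lm:band}, every fixed element of $G_{\hat L_j}$ is a moderate word in these generators.

\begin{lm}[Orthogonality]\label{lm:orth}
Let $Y$ be $F\cup\beta$ or $X\bs F$. If $\xi$ is a point, and $w$ has moderate norm and is almost fixed by $G_Y$, then $\langle \gamma\xi-\xi,w\rangle\approx0$ for every moderate $\gamma\in G_Y$.
\end{lm}
\begin{proof}
The function $\gamma\mapsto\langle\gamma\xi-\xi,w\rangle$ is additive on moderate words, up to a negligible error. Each generator lies in the group of a subsurface of genus at least $3$ and bounded type. That group is perfect, so the generator is a product of boundedly many commutators of moderate words.
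\end{proof}

\begin{lm}[One layer]\label{lm:layer}
There is a fixed probability measure $a_j$ on $G_{\hat L_j}$ with the following property. Let $i=j\pm1$. If the generators of $G_{L_i\cup L_j}$ move $v$ by at most $\delta$, then
\[
\|(T_{c_i}-1)a_jv\|\leq\tfrac12\|(T_{c_i}-1)v\|+C\delta .
\]
\end{lm}
\begin{proof}
Model $\hat L_i\cup\hat L_j$ on an annulus crossed by $512$ parallel lines, the first being the co-core $\alpha$ of $\beta$. Realize the handles of $L_j$ as bridges, one over each line. Realize one handle of $L_i$ as a bridge over the last $256$ lines, and let $c_i$ run around the annulus over this bridge. After sliding their endpoints to those of $\alpha$, the lines are pairwise adjacent. The first $256$ have the form $\gamma\alpha$ with $\gamma\in G_{\hat L_j}$. Let $a_j$ be the average of these $256$ elements.

Suppose $\delta=0$. Then $\gamma\alpha\mapsto\gamma v$ is well defined. By Lemma \ref{lm:band} it sends the lines to $512$ vectors with a common mutual distance $d\leq2\|(T_{c_i}-1)v\|$. The barycentres of the two halves are at distance $d/16$. The first is $a_jv$, and the second is fixed by $T_{c_i}$. This gives the inequality with $\frac14$ in place of $\frac12$, and the argument applies to any affine isometric action on a Hilbert space.

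In general the left side is $O(\|(T_{c_i}-1)v\|+\delta)$ by Lemma \ref{lm:band}. If no $C$ worked, there would be counterexamples with $\|(T_{c_i}-1)v\|=1$ and $\delta\to0$. Their ultralimit, based at $v$, would contradict the previous case.
\end{proof}

The \emph{gate} of $\beta$ is the moderate measure $a_\beta:=a_1\cdots a_m$. Gates of disjoint arcs commute, and $sa_\beta s^{-1}=a_{s\beta}$ for $s\in G_X$. For a system $\sigma$ of disjoint arcs, each with a track, put $a_\sigma:=\prod_{\beta\in\sigma}a_\beta$.

\begin{prop}[The effect of a gate]\label{prop:gate}
Let $v$ be a point almost fixed by $G_F$. Then $a_\beta v$ is almost fixed by $G_{F\cup\beta}$. If $\sigma$ is filling, then $a_\sigma v$ is almost fixed by $G_{X\bs F}$.
\end{prop}
\begin{proof}
Put $v_j=a_j\cdots a_mv$. The group $G_{L_{j-1}\cup L_j}$ commutes with $a_{j+1},\dots,a_m$, so it almost fixes $v_{j+1}$. Since it carries $c_j$ to $c_{j-1}$, Lemma \ref{lm:layer} gives
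\[
\|(T_{c_{j-1}}-1)v_j\|\leq\tfrac12\|(T_{c_j}-1)v_{j+1}\|+\text{negligible}.
\]
So $T_{c_0}$ almost fixes $a_\beta v$, and by symmetry so does $T_{c_{m+1}}$. The same holds for moderate elements of $G_F$ supported off $L_1\cup\dots\cup L_m$, because they commute with $a_\beta$.

By Remark \ref{rem:move}(b) we may assume that the track passes through the first handle of the chain $F$, and then crosses the chain along the next $512(m+2)$ handles. With spare handles further along the chain, build in the same way a second track, disjoint from the first, for a parallel copy of $\beta$. We arrange that every bond of $F$ misses one of the two tracks. Let $a'_\beta$ be the second gate.

The crossing curves of either tube are images of an end curve $c_0$ or $c_{m+1}$ of the other, under moderate elements of $G_F$ supported off the inner layers of the other. Therefore
\[
a_\beta v\approx a'_\beta a_\beta v=a_\beta a'_\beta v\approx a'_\beta v .
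\]
Each generator of $F$ commutes with $a_\beta$ or $a'_\beta$, so it almost fixes $a_\beta v$. This proves the first claim.

As the gates commute, $a_\sigma v$ is almost fixed by $G_{F\cup\beta}$ for all $\beta\in\sigma$. If $\sigma$ fills, then $G_{F\cup\sigma}\to G_{X\bs F}$ is onto. Lemma \ref{lm:band}, applied in a fixed subsurface, writes the generators that involve $X$ as moderate words in those of the surfaces $F\cup\beta$.
\end{proof}

\subsection{Ladders}

Draw a chain $W=W_1\bs\cdots\bs W_n$ of single handles as a horizontal strip. Glue below it a chain $F=F_1\bs\cdots\bs F_n$, with $F_i$ under $W_i$. This is the chain $W\bs F$ folded in two. We call it a \emph{ladder} with \emph{columns} $W_i\bs F_i$ if its genus is moderate and each $F_i$ has genus at least $\kappa m$, for a large fixed $\kappa$.

In each $W_i$ fix a filling system $\sigma_i$ of two arcs, with tracks in $F_i$ whose complement is connected. For $X=W_i\bs W_{i+1}$, any fixed number of further disjoint tracks, with prescribed new feet, can be added in $F'=F_i\bs F_{i+1}$ once $\kappa$ is large. To do so, add them one at a time, each through a spare handle, so that the complement stays connected.

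\begin{lm}[Joining two chains]\label{lm:join}
In a ladder with $m$ columns there is a moderate measure $A$, supported off the last column, with the following property. If a point $v$ is almost fixed by $G_W$ and $G_F$, then $Av$ is almost fixed by $G_{W\bs F}$.
\end{lm}
\begin{proof}
Pick $\beta_i\in\sigma_i$, let $b_i$ be its gate, and put $A=b_1\cdots b_{m-1}$. Let $X,F'$ be as above. We claim that a point $u$ almost fixed by $G_X$ and $G_{F'}$ satisfies
\begin{equation}\label{eq:half}
\|(1-b_i)b_{i+1}u\|^2\leq\tfrac12\|(1-b_{i+1})u\|^2+\text{negligible},
\end{equation}
and likewise with $i$ and $i+1$ exchanged.

Consider $\beta_i$, $\beta_{i+1}$ and their band sum along $I$. These are three disjoint non-separating arcs, and each lies, up to isotopy, in the union of $F'$ and the other two. Give the third a track. For each such arc $\beta$ put $p_\beta=a_\beta u$, and let $q$ be the image of $u$ under all three gates. By Proposition \ref{prop:gate} and Lemma \ref{lm:band}, any two gates already send $u$ to $q$, up to a negligible error.

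By Lemma \ref{lm:orth}, $p_\beta-q$ is then almost orthogonal to $u-p_\beta$, and to $p_{\beta'}-q\approx p_{\beta'}-a_\beta p_{\beta'}$ for $\beta'\neq\beta$. The same lemma shows that $p_\beta$ almost minimizes the distance from $u$ among points almost fixed by $G_{F'\cup\beta}$. Since $G_X$ is transitive on non-separating arcs, the three numbers $\|u-p_\beta\|$ almost agree, and so do the three numbers $\|p_\beta-q\|$. Up to negligible errors, Bessel's inequality gives
\[
3\|p_\beta-q\|^2\leq\|u-q\|^2=\|u-p_\beta\|^2+\|p_\beta-q\|^2,
\]
which is \eqref{eq:half}.

Now let $i\leq m/2$ and $u=\prod_{j>i+1}b_jv$. The group of two columns commutes with the gates of all other columns, so \eqref{eq:half} can be iterated from the right end. We get $b_{i+1}u\approx u$. Hence $u$ is almost fixed by $G_{F'\cup\beta_{i+1}}$ and by $G_X$, and therefore by $G_{X\bs F'}$. The same is then true of $Av\approx\prod_{j<i}b_ju$. For $i>m/2$ we iterate from the left end. Every generator of $W\bs F$ lies in two adjacent columns.
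\end{proof}

Let $\mu_Y$ be the mean of the identity and of the uniform measure on the $n_Y$ generators of $Y$. It is a positive contraction, and the spectral theorem gives, for each generator $s$,
\begin{equation}\label{eq:walk}
\|(s-1)\mu_Y^t\,y\|^2\leq 2n_Y\,t^{-1}\|y\|^2 .
\end{equation}

\begin{lm}[Producing an almost fixed point]\label{lm:produce}
In a ladder, let $\xi$ be a point with $(s-1)(s'-1)\xi\approx0$ for all generators $s$ of $W$ and $s'$ of $F$. Then some point at moderate distance from $\xi$ is almost fixed by $G_W$.
\end{lm}
\begin{proof}
Let $a=\prod_ia_{\sigma_i}$, with adjoint $a^*$. We claim that
\begin{equation}\label{eq:frag}
\langle(s-1)a^*\xi,w\rangle\approx0
\end{equation}
for each generator $s$ of $W$ and each $w$ of moderate norm almost fixed by $G_F$.

Say $s$ is supported in $X=W_i\bs W_{i+1}$, and put $\sigma=\sigma_i\cup\sigma_{i+1}$. Moving the gates of the other columns onto $w$, we may replace $a$ by $a_\sigma$, with $w$ still almost fixed by $G_{F'}$. By Lemma \ref{lm:family} there are filling systems $\sigma=\sigma^0,\dots,\sigma^p=s\sigma$, consecutive ones being disjoint, and we provide them with tracks in $F'$. By Proposition \ref{prop:gate}, $a_{\sigma^j}w$ is almost fixed by $G_{X\bs F'}$. So Lemma \ref{lm:orth} gives $\langle a_{\sigma^j}^*(b\xi-\xi),w\rangle\approx0$ for every moderate measure $b$ on this group. Hence
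\[
\langle a^*_{\sigma^j}\xi,w\rangle\approx\langle a^*_{\sigma^j}a^*_{\sigma^{j+1}}\xi,w\rangle\approx\langle a^*_{\sigma^{j+1}}\xi,w\rangle,
\]
and $\langle a^*_{s\sigma}\xi,w\rangle\approx\langle a^*_{s\sigma}s\xi,w\rangle=\langle sa^*_\sigma\xi,w\rangle$. This proves \eqref{eq:frag}.

Let $\nu=\mu_F^t$ with $t=\lceil e^{\eta m}\rceil$, where $\eta>0$ is so small that $\nu(s-1)\xi\approx(s-1)\xi$. Put $\xi'=\xi-\nu(\xi-a^*\xi)$. Then $(s-1)\xi'\approx\nu(s-1)a^*\xi$. The squared norm of this vector is the left side of \eqref{eq:frag} for $w=\nu^2(s-1)a^*\xi$, and this $w$ is almost fixed by $G_F$ by \eqref{eq:walk}.
\end{proof}

\section{Spectral gap and angles}\label{sec:gap}

We write $P_H$ for the orthogonal projection onto the invariants of a group $H$, and $P_Y$ for $P_{G_Y}$.

\subsection{The spectral gap}

Consider a graph with handles as in Section \ref{sec:top}, partitioned into subtrees of moderate size, called \emph{blocks}. Assume that each edge between two blocks is the middle edge of a path of $2m^3$ bivalent vertices contained in those blocks, and that these paths are disjoint.

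\begin{lm}[Joining the blocks]\label{lm:blocks}
Let $\xi\in V$ and $D_W>0$. Suppose that, for each block $W$, the generators of the bonds meeting $W$ move $\xi$ by at most $D_W$, and $\xi/D_W$ is at moderate distance from a vector almost fixed by $G_W$. Then there is $\xi'$ with $\|\xi'-\xi\|\leq m^C\sum_W D_W$ such that a generator of a bond with ends in $W,W'$ moves $\xi'$ by at most $Ce^{-\ep m}(D_W+D_{W'})$.
\end{lm}
\begin{proof}
Let $\nu_W=\mu_W^t$ with $t=\lceil e^{\eta m}\rceil$ and $\eta$ small. By the hypothesis and \eqref{eq:walk}, $\nu_W\xi/D_W$ is at moderate distance from $\xi/D_W$ and is almost fixed by $G_W$. The $\nu_W$ are commuting contractions, and a generator commutes with those of the blocks that its bond does not meet. So $\xi_1=\prod_W\nu_W\xi$ satisfies the required bound inside the blocks. A bond between $W$ and $W'$ moves $\xi_1$ by at most $m^C(D_W+D_{W'})$.

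Around each such bond fold a ladder with $m$ columns, and apply to $\xi_1$ the product of the measures $A$ of Lemma \ref{lm:join}. These commute with each other, and each commutes with all generators outside its own ladder. The result is $\xi'$.
\end{proof}

\begin{prop}[Spectral gap]\label{prop:gap}
There are $g_1$ and $C$ such that, for $g\geq g_1$ and every vector $\xi$ in a unitary representation of $G_g$,
\[
\|\xi-P_{G_g}\xi\|\leq Cg\,d(\xi),\qquad d(\xi):=\max_s\|s\xi-\xi\|,
\]
where $s$ runs over the generators of the chain $\Sigma_g$.
\end{prop}
\begin{proof}
\emph{Step 1: an auxiliary group.} The cube-connected cycles graph is trivalent and vertex-transitive, with $r=m2^m$ vertices and diameter $O(m)$. Put $2m^3$ new vertices on each edge. The new graph has $n\leq r^2$ vertices and is partitioned into $r$ tripods, which are our blocks. Draw it in the plane with straight edges in general position. Insert a handle at each vertex, and a bridge at each crossing. We obtain a copy of $\Sigma_{g_1}$ with $g_1=O(n^2)$, which we view as a chain by ordering its handles from left to right. By Remark \ref{rem:move}, the generators of the graph are words of length $n^{O(1)}$ in those of the chain.

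Let $K$ be the group they generate, and put $\Delta_s=(1-s)^*(1-s)$ and $\Delta=\sum_s\Delta_s$. We claim that, for $m$ large, $\Delta$ has no spectrum in $(0,n^{-2})$. Otherwise, after passing to an ultrapower, there is a unit vector with $\Delta\xi=\lambda\xi$ and $0<\lambda<n^{-2}$. If $s,s'$ belong to disjoint edges, then
\[
e(s,s'):=\|(1-s)(1-s')\xi\|^2=\langle\Delta_s\xi,\Delta_{s'}\xi\rangle .
\]
Each edge meets boundedly many others, so expanding $\|\Delta\xi\|^2=\lambda^2$ gives $\sum e(s,s')\leq C\lambda$, the sum being over disjoint edges.

For a block $W$, let $F$ be a random translate of a fixed simple path with $m^5$ vertices. It misses $W$ with probability at least $\frac12$. In that case join it to $W$ by a random shortest path, and put
\[
D_W^2=\sum_s\|(1-s)\xi\|^2+r\sum_{s\text{ in }W,\ s'\text{ in }F}e(s,s')+\lambda/r,
\]
where the first sum is over the bonds meeting $W$, $F$ or the joining path. Orbits of edges under the automorphisms of the graph have at least $r/2$ elements. So an edge lies in $F$ with probability at most $m^C/r$, and it is expected to occur in the first sum for at most $m^C$ blocks. Hence the choices can be made so that $\sum_WD_W^2\leq m^C\lambda$.

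Since $r^{-1/2}$ is negligible, Lemma \ref{lm:produce} applies to $\xi/D_W$, by Remark \ref{rem:move}(a). Lemma \ref{lm:blocks} then gives $\xi'$ with $\|\xi'-\xi\|\leq m^C\sqrt{r\lambda}<\frac12$ and $\langle\Delta\xi',\xi'\rangle<\lambda/4$. This contradicts
\[
\lambda/2\leq|\langle\Delta\xi,\xi'\rangle|\leq\lambda^{1/2}\langle\Delta\xi',\xi'\rangle^{1/2}.
\]

\emph{Step 2: subchains.} By Step 1, $\|\xi-P_K\xi\|\leq n^{O(1)}d(\xi)$ for every $\xi$. The group $K$ contains the group of a spanning tree. By Remark \ref{rem:move}, the latter is conjugate to the group of any subchain of genus $n$ by a word of length $n^{O(1)}$. So, for every $g\geq g_1$ and every subchain $W\subset\Sigma_g$ of genus at most $n$,
\[
\|\xi-P_W\xi\|\leq n^{O(1)}d(\xi),
\]
with an exponent independent of $m$ and $g$.

\emph{Step 3: iteration.} Cut $\Sigma_g$ into blocks of genus between $n/3$ and $n$. By Step 2, Lemma \ref{lm:blocks} applies with parameter $\lfloor n^{1/4}\rfloor$ and $D_W=d(\xi)$. Fix $m$, and hence $n$ and $g_1$, large enough. We get $\xi'$ with $d(\xi')\leq d(\xi)/2$ and $\|\xi'-\xi\|\leq Cg\,d(\xi)$. The iterates converge to an invariant vector.
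\end{proof}

\subsection{Angles}

\begin{cor}[Subsurfaces containing filling tubes]\label{cor:tubes}
In the setting of Section \ref{ssc:gates}, let $Y\subset X\bs F$ contain the tubes of a filling system. Then $\|P_YP_F-P_{X\bs F}\|$ is negligible.
\end{cor}
\begin{proof}
Let $v$ be a unit vector fixed by $G_F$. By Propositions \ref{prop:gate} and \ref{prop:gap}, $a_\sigma v\approx P_{X\bs F}\,a_\sigma v=P_{X\bs F}\,v$. Moreover $P_Yv=P_Ya_\sigma v$.
\end{proof}

\begin{cor}[Large overlap]\label{cor:angle}
Let $U,Y,U'$ have one boundary component each, with $U,U'$ attached to $Y$ along disjoint intervals. If $Y$ has genus $h$, then in every unitary representation
\[
\|P_{U\bs Y}P_{Y\bs U'}-P_{U\bs Y\bs U'}\|\leq Ce^{-\ep h},
\]
with absolute constants.
\end{cor}
\begin{proof}
If $U,U'$ are single handles, apply Corollary \ref{cor:tubes} with $X=U$, two tracks in $Y$, and $m$ proportional to $h$. In general let $P_{i,j}$ be the projection for $Y$ together with $i$ handles of $U$ and $j$ handles of $U'$. Then
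\[
\|P_{i+1,j}P_{i,j+1}-P_{i+1,j+1}\|\leq Ce^{-\ep(h+i+j)}.
\]
The projections decrease in each index. Telescoping in $j$ and then in $i$ bounds $\|P_{i,0}P_{0,j}-P_{i,j}\|$ by the sum of all these errors.
\end{proof}

\section{Sublattices of $L^1$}\label{sec:L1}

Let $M$ be an $L^1$-space. The Mazur map $f\mapsto\operatorname{sgn}(f)|f|^{1/2}$ is a bijection onto the corresponding $L^2$-space, uniformly continuous on bounded sets in both directions. It takes closed sublattices to closed sublattices and $L^1$-modules to orthogonal representations.

A closed sublattice $N\subset M$ thus gives an orthogonal projection $P_N$ in $L^2$. It also has a canonical contractive projection $E_N:M\to N$ \cite{Do}. On the support of any $0\leq f\in N$, after the change of density by $f$, both are the conditional expectation onto the $\sigma$-algebra generated by $N/f$. Both vanish on functions disjoint from $N$. The projection $E_N$ commutes with every lattice isometry preserving $N$. Put
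\[
\cos(N,N'):=\|P_NP_{N'}-P_{N\cap N'}\|.
\]
For a group $A$ we write $E_A$ for $E_{M^A}$. By the mean ergodic theorem, on the support of $M^A$ it is a strong limit of averages over $A$. In particular, the projections of commuting groups commute.

We use $\prod_n$ for Banach ultraproducts along a fixed non-principal ultrafilter. An ultraproduct of $L^1$-spaces is an $L^1$-space, compatibly with the Mazur map. For $N=\prod N_n$ we have $P_N=\prod P_{N_n}$. However, $E_N$ may differ from $\prod E_{N_n}$.

\begin{lm}[Almost orthogonal sublattices]\label{lm:lattice}
For every $r$ there is $\ep_r>0$ such that the following hold for families of $r$ closed sublattices with pairwise cosines at most $\ep_r$.
\begin{itemize}
\item[(i)] Intersections commute with ultraproducts of such families. Hence bounds on the cosines pass to the limit.
\item[(ii)] If $\cos(N,N')=0$, then $E_NE_{N'}=E_{N\cap N'}$.
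\item[(iii)] The vector space $M$ has an algebraic basis such that each sublattice of the family is spanned by a part of it.
\end{itemize}
\end{lm}
\begin{proof}
(i) The complementary projections $Q_i$ in $L^2$ satisfy $Q_iQ_j+Q_jQ_i\geq-\ep_r(Q_i+Q_j)$ \cite[Lemma 6.3]{FNW}. So $(\sum Q_i)^2\geq(1-r\ep_r)\sum Q_i$ for every subfamily. Thus a vector close to all its members is close to their intersection.

(ii) We have $P_NP_{N'}=P_{N\cap N'}$. On the support of an element of $N\cap N'$, this is the required identity of conditional expectations. Off these supports it says that positive elements of $N$ and $N'$ have orthogonal square roots. So they are disjoint, and $E_NE_{N'}=0$ there.

(iii) By \cite[Chapter 1, Propositions 7.1 and 7.2]{PP}, such a basis exists if, for every subfamily $(N^i)$, the complex
\[
\cdots\longrightarrow\bigoplus_{i<j}N^i\cap N^j\longrightarrow\bigoplus_iN^i\longrightarrow M
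\]
is exact except at $M$. Suppose that this fails for a sequence of families with cosines tending to zero. Then the $n$-th complex has a unit cycle at distance more than $\frac12$ from the boundaries of all chains of norm at most $n$, since otherwise iteration would give exactness. So the ultraproduct complex is not exact either. But by (i) and (ii) it is the complex associated with commuting projections, which is exact.
\end{proof}

Mapping class groups have free resolutions of finite type. We fix one for each group, so that cochain spaces are finite direct sums of copies of $M$.

\begin{lm}[Averaging over a commuting subgroup]\label{lm:local}
Let $M$ be an $L^1$-module of $G_g$, and let $H,A$ be the groups of two disjoint subsurfaces. Suppose that every coboundary $y\in C^k(H,M)$ has a primitive of norm at most $C\|y\|$. If a cocycle $x\in C^k(H,M)$ represents the restriction of a class on $G_g$, then $x-E_Ax$ has a primitive of norm at most $2C\|x\|$.
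\end{lm}
\begin{proof}
Only countably many functions are involved, so we may assume that the underlying measure is finite. There are probability measures $\mu_n$ on $A$ with $\mu_nx\to E_Ax$ in measure. Indeed, on the support of $M^A$ we use the mean ergodic theorem. On its complement $L^2$ has no invariant vector, so $\inf_{a\in A}\int|af|^{1/2}=0$ for all $f$. Thus one further translation makes that part small in measure.

As $A$ commutes with $H$, it fixes the restricted class. So $x-\mu_nx=\delta\theta_n$ with $\|\theta_n\|\leq2C\|x\|$. Pass to a subsequence along which $\mu_nx$ converges almost everywhere. By Koml\'os' theorem \cite{Kom}, the Ces\`aro means of a further subsequence of $(\theta_n)$ converge almost everywhere to some $\theta$, and $\|\theta\|\leq2C\|x\|$. The operator $\delta$ is a finite combination of weighted composition operators, so it is continuous in measure. Hence $\delta\theta=x-E_Ax$.
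\end{proof}

\section{A vanishing theorem}\label{sec:van}

We prove Theorem \ref{D} by induction on $k$. The case $k=0$ is trivial. Throughout this section $k\geq1$, and we assume the theorem in degrees less than $k$. By Proposition \ref{prop:gap} and the Mazur map, invariants under a fixed $G_g$ with $g\geq g_1$ commute with ultraproducts.

\begin{lm}[Bounded primitives]\label{lm:closed}
For $g$ large there is $C_g$ such that, for every $L^1$-module $M$, each coboundary $y\in C^k(G_g,M)$ has a primitive of norm at most $C_g\|y\|$.
\end{lm}
\begin{proof}
Otherwise there are bounded $\theta_n\in C^{k-1}(G_g,M_n)$, at distance $1$ from the cocycles, with $\delta\theta_n\to0$. Their ultraproduct is a cocycle. By induction it is the sum of a coboundary and of real cocycles tensored with invariant vectors. Both kinds of terms lift to sequences of cocycles, a contradiction.
\end{proof}

\begin{lm}[Removing a handle]\label{lm:inj}
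For $g$ large and every $L^1$-module $M$, the restriction $H^k(G_g,M)\to H^k(G_{g-1},M)$ is injective.
\end{lm}
\begin{proof}
Consider the semi-simplicial set of ordered systems of disjoint handles tethered to the boundary. Its set of $p$-simplices is $G_g/G_{g-p-1}$, and it is $\frac{g-3}2$-connected \cite{HV}, \cite[Section 5.6]{RW}. So in degrees at most $k$ there is a spectral sequence
\[
E_1^{pq}=H^q(G_{g-p-1},M)\Longrightarrow H^{p+q}(G_g,M).
\]
Let $C^\bullet$ be the complex of equivariant $M$-valued cochains. By induction and Harer stability \cite{Wa}, the row $q<k$ is $H^q(G_g,\RR)\otimes C^\bullet$ for $p\leq k+1$. It therefore suffices to show that $C^\bullet$ is exact in degrees $1,\dots,k$.

As in Lemma \ref{lm:lattice}(iii), we may check this in an ultraproduct with $g_n\to\infty$. There a simplex $\sigma$ means a sequence of simplices. Let $E_\sigma$ be the canonical projection onto the ultraproduct of the invariants of their stabilizers. For a cocycle $f$ put $\theta(\tau)=E_\tau f(v,\tau)$. This does not depend on the additional vertex $v$, because the stabilizer of $\tau$ is transitive on the choices. The stabilizers of $\sigma$ and $(v,\partial_j\sigma)$ are the groups of two surfaces as in Corollary \ref{cor:angle}. By Lemma \ref{lm:lattice}(ii), applying $E_\sigma$ to the identity $\delta f(v,\sigma)=0$ gives
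\[
f(\sigma)=\sum_j(-1)^jE_\sigma f(v,\partial_j\sigma)=\sum_j(-1)^jE_{\partial_j\sigma}f(v,\partial_j\sigma)=\delta\theta(\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
\emph{Step 1: a fixed surface.} Fix $X=\Sigma_h$ such that the inductive hypothesis, Harer stability and the two lemmas hold from genus $h$ on. Take $\calN$ from Lemma \ref{lm:family}, and label its orbits of vertices by $l=1,\dots,t$, with $t\geq k+3$. Form
\[
S_0=X\bs F_0,\qquad S=S_0\bs B_1\bs\cdots\bs B_t,
\]
where $F_0$ is attached along $I$ and the $B_l$ along disjoint intervals of $\partial F_0$. The arcs at the vertices with label $l$ have finitely many pairs of feet. Join each pair by a \emph{closing arc} in $F_0\cup B_l$ that passes once through $B_l$. If the genera are large, all closing arcs can be chosen disjoint, with connected complement in $F_0$ and in each $B_l$. We also require $S_0$ and the $B_l$ to have genus so large that the bound of Corollary \ref{cor:angle} is at most $\ep_{2t}$.

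Closing up $\sigma_v$ gives disjoint curves. Let $\tau_v$ be the product of the twists about them. Then $\tau_{sv}=s\tau_vs^{-1}$ for $s\in G_X$, and the elements at adjacent vertices commute. For $L\subset\{1,\dots,t\}$, let $H_L$ be the group of the surface obtained from $S$ by deleting the $B_l$ with $l\in L$. It contains $G_X$, and it contains $\tau_v$ if the label of $v$ is not in $L$.

\emph{Step 2: a limiting class.} The map in the theorem is split injective, because of the projection onto the invariants. If it is not onto for a sequence $g_n\to\infty$, there are modules $M_n$ and non-zero classes in $H^k(G_{g_n},\ker E_{G_{g_n}})$. Realize $\Sigma_{g_n}$ by enlarging each $B_l$ to a surface $B_l^+=B_l\bs(\text{handles})$ of genus about $g_n/t$, and let $F$ be the complement of $X$. For a subsurface $Y$, which may depend on $n$, put
\[
M=\prod M_n,\qquad M(Y)=\prod M_n^{G_Y},\qquad\pi=\prod(1-E_{G_{g_n}}).
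\]
By Lemma \ref{lm:inj} the classes stay non-zero on $G_S$, and by Lemma \ref{lm:closed} the coboundaries there form a closed subspace. After rescaling, we can represent the classes by bounded cocycles with values in $\ker E_{G_{g_n}}$ and at distance $1$ from the coboundaries. These define $0\neq x\in H^k(G_S,M)$ with $\pi x=x$. By Lemma \ref{lm:inj} again,
\begin{equation}\label{eq:nonzero}
x|_{G_X}\neq0 .
\end{equation}
By Lemmas \ref{lm:local} and \ref{lm:closed}, $x|_{H_{\{l\}}}$ has a representative with values in $M(B_l^+)$, and $x|_{G_X}$ has one with values in $M(F)$. In particular, the $G_X$-equivariant map
\[
\rho:=\pi\circ E_{M(F)}:M\longrightarrow M
\]
fixes the class $x|_{G_X}$. We will show that it also kills this class.

\emph{Step 3: the class vanishes on a coset complex.} Let $\mathcal C$ be the $G_S$-complex whose simplices are the cosets $\gamma H_L$ with $L\neq\emptyset$, the faces being obtained by shrinking $L$. Put
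\[
U_L=\sum_{l\in L}M(B_l^+)+\sum_{l\notin L}\bigl(M^{H_L}\cap M(B_l^+)\bigr).
\]
These subspaces are $H_L$-invariant and increase with $L$. So $\gamma H_L\mapsto M/\gamma U_L$ is a coefficient system $\overline M$ on $\mathcal C$. We claim that the image of $x$ in $H^k_{G_S}(\mathcal C,\overline M)$ is zero. Consider the spectral sequence
\[
E_1^{pq}=\bigoplus_{|L|=p+1}H^q(H_L,M/U_L)\Longrightarrow H^{p+q}_{G_S}(\mathcal C,\overline M).
\]
The ultraproducts of the projections for $H_L$ and for the $G_{B_l^+}$ with $l\in L$ commute. They split off the first sum in $U_L$, and the invariants of the quotient. The second sum consists of invariants. So $M/U_L$ is isomorphic to an algebraic direct summand of the $H_L$-module $M$. By induction, for $q<k$,
\[
H^q(H_L,M/U_L)=H^q(G_S,\RR)\otimes M^{H_L}/(M^{H_L}\cap U_L).
\]

The $2t$ groups $G_{S_0\bs B_l}$ and $G_{B_l^+}$ pairwise either commute or satisfy the hypothesis of Corollary \ref{cor:angle}. By Lemma \ref{lm:lattice}, $M$ has a basis adapted to all the subspaces $M(S_0\bs B_l)$ and $M(B_l^+)$. For $|L|<t$ we have $M^{H_L}=\bigcap_{l\notin L}M(S_0\bs B_l)$. So $M^{H_L}/(M^{H_L}\cap U_L)$ is spanned by the basis vectors $f$ that lie in no $M(B_l^+)$ and satisfy
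\[
L\supset T(f):=\{l:\ f\notin M(S_0\bs B_l)\}.
\]
For each $f$, the non-empty sets $L\supset T(f)$ span a cochain complex that is exact in degrees $1,\dots,t-2$. Thus the rows $q<k$ are exact in degrees $1,\dots,k$, and $H^k_{G_S}(\mathcal C,\overline M)$ injects into $E_1^{0k}$. The image of $x$ there is zero by Step 2, which proves the claim.

\emph{Step 4: $\rho$ factors through the coefficient system.} Take a simplex of $\calN$, let $L$ be its set of labels, and let $\tau$ be the product of the $\tau_v$ over its vertices. We claim that $\rho(\tau U_L)=0$. By Lemma \ref{lm:lattice}(i), $\tau U_L$ is contained in the sum of the spaces $M(Y)$ with
\[
Y=\tau B_l^+\quad(l\in L)\qquad\text{or}\qquad Y=\tau(S_0\bs B_l^+)\quad(l\notin L).
\]
Each such $Y$ contains the tubes of a filling system of $X$, with $m$ proportional to $g_n$.

In the first case $Y=\tau_vB_l^+$, where $v$ has label $l$. Choose disjoint curves $d_\beta\subset B_l$, for $\beta\in\sigma_v$, such that $d_\beta$ meets the closing arc of $\beta$ once and misses the others. The curve $\tau_vd_\beta\subset Y$ meets $X$ in a copy of $\beta$. It meets $F$ in an arc that crosses $d_\beta$ once, and so is non-separating. Slide a fixed proportion of the handles of $B_l^+$ onto each $d_\beta$, avoiding the closing arcs, and keep the others as spare handles. This gives the tubes.

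In the second case, take a parallel copy of one of the systems of the simplex. Close it up by disjoint tracks in $F_0\cup B_l^+$ that avoid the closing arcs with labels in $L$, using handles of $B_l^+$. The resulting tubes are fixed by $\tau$, so they lie in $Y$.

Corollary \ref{cor:tubes} and Lemma \ref{lm:lattice}(ii) now give $E_{M(F)}M(Y)\subset M(\Sigma_{g_n})\subset\ker\pi$, as claimed.

\emph{Step 5: conclusion.} Sending a simplex of $\calN$ to the coset $\tau H_L$ respects faces and is $G_X$-equivariant, by Step 1. By Step 4, $\rho$ maps the pull-back of $\overline M$ to the constant system $M$. So, by Step 3, $\rho(x|_{G_X})$ vanishes in $H^k_{G_X}(\calN,M)$. This group is $H^k(G_X,M)$ because $\calN$ is $k$-connected. Since $\rho$ fixes $x|_{G_X}$, this contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Universally irreducible subvarieties of $\calM_g(\Gamma)$}\label{sec:geo}

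\subsection{The class of a subvariety}

Let $\lambda_i$ be the Chern classes of the Hodge bundle $\mathbb E$.

\begin{prop}[Non-vanishing of the class]\label{prop:class}
An irreducible subvariety $Z\subset\calM_g$ of codimension $c\leq g-3$ has non-zero class in $H^{2c}(\calM_g,\RR)$.
\end{prop}
\begin{proof}
A general point $C$ of $Z$ is not hyperelliptic, since $\dim Z\geq2g$. Let $Q\subset H^0(K_C^2)$ be the conormal space there. We first find a base-point-free pencil $R=\langle\omega_1,\omega_2\rangle\subset H^0(K_C)$ with
\begin{equation}\label{eq:pencil}
Q\cap R\cdot H^0(K_C)=0 .
\end{equation}
Let $\omega_1$ be general, with zeros $p_1,\dots,p_{2g-2}$. By uniform position \cite[Chapter III]{ACGH}, any $g-1$ of them impose independent conditions on $H^0(K_C)$, and any $c$ of them do so on $Q$. The evaluations $\ell_j$ at $p_j$ therefore define hyperplanes with normal crossings in $\PP(H^0(K_C)/\omega_1)=\PP^{g-2}$. Moreover, for $0\neq q\in Q$ the residues $r_j=\operatorname{res}_{p_j}(q/\omega_1)$ are not all zero, and their sum is zero.

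Suppose $q=\omega_1\eta_1+\omega_2\eta_2$ with all $\ell_j(\omega_2)\neq0$. For every $\eta\in H^0(K_C)$,
\[
\sum_jr_j\,\frac{\ell_j(\eta)}{\ell_j(\omega_2)}=\sum_j\operatorname{res}_{p_j}\frac{\eta_2\eta}{\omega_1}=0 .
\]
So $[\omega_2]$ is a zero of $\sum r_j\,d\log\ell_j$. As a logarithmic form, this has no zero on its polar divisor, which is non-empty and ample. Hence it has finitely many zeros. As $[q]$ varies, these sweep out a set of dimension at most $c-1<g-2$. A general $\omega_2$ thus satisfies \eqref{eq:pencil}.

Let $p:\mathbb G\to Z$ be the Grassmann bundle of rank two quotients of $\mathbb E$. Let $\Xi$ be the first Chern form of the universal quotient for the Hodge metric. By Griffiths' curvature formula, $\Xi\geq0$. At the quotient $H^0(K_C)/R^\perp$ it is positive along the fibre, and its null space in the horizontal directions is the annihilator of $R\cdot H^0(K_C)$. The latter space has dimension $2g-1$ by the base-point-free pencil trick. By \eqref{eq:pencil}, $\Xi$ has rank $2(g-2)+2g-1=4g-5$ at this point. The form $c_1(\mathbb E)$ is semipositive, and positive at $C$ by Noether's theorem. Therefore
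\[
\int_Zp_*(\Xi^{4g-5})\wedge c_1(\mathbb E)^{g-2-c}>0 .
\]
The form $p_*(\Xi^{4g-5})$ is an invariant polynomial in the curvature of $\mathbb E$, namely a combination of products $s_as_b$ of Segre forms with $a+b=2g-1$. Integrals of such forms compute Chern numbers on the closure $\overline Z\subset\overline\calM_g$ \cite[Section 5]{Ko}. Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$ gives $s_a=\pm\lambda_a$, so
\[
\lambda_g\lambda_{g-1}\lambda_1^{g-2-c}\cdot[\overline Z]\neq0 .
\]
If $[Z]=0$, then $[\overline Z]$ is pushed forward from the normalization of the boundary \cite[8.2.8]{De}. But $\lambda_g\lambda_{g-1}$ vanishes there \cite{Fa}.
\end{proof}

\subsection{Finiteness of the number of components}

To prove Theorems \ref{A} and \ref{C} we may replace $Z$ by its image in $\calM_g$. The set $\Omega$ of irreducible components of $\wti Z$ is then a transitive $\Mod_g$-set.

Map a contractible free $\Mod_g$-complex equivariantly to $\calT_g$, in general position with respect to $\wti Z$. Assign to each $2c$-cell its intersection numbers with the components of $\wti Z$, where $c$ is the codimension. The components form a locally finite family, so this is a cocycle with values in $\RR[\Omega]$. Pulling it back to $G_g$ gives
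\[
z\in H^{2c}(G_g,\RR[\Omega]).
\]
The sum of the coefficients sends $z$ to the pull-back of $[Z]$, and it factors through $\ell^1(\Omega)$.

\begin{proof}[Proof of Theorem \ref{A}]
If $\Omega$ is infinite, then $\ell^1(\Omega)$ has no non-zero invariants. So $H^{2c}(G_g,\ell^1(\Omega))=0$ for $g$ large, by Theorem \ref{D}. Harer stability then gives $[Z]=0$, contradicting Proposition \ref{prop:class}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
We argue as in \cite[Section 4]{MS}. By Theorem \ref{A}, the subgroup $\Gamma'\subset\Gamma$ preserving every component of $\wti Z$ has finite index. These components have distinct images in $\calM_g(\Gamma')$, so absolute irreducibility forces $\wti Z$ to be irreducible.

The divisor of a modular form has finitely many components in $\calT_g$, by Theorem \ref{A}. Since $\calT_g$ is Stein and contractible, each is the divisor of a holomorphic function, which is then irreducible.
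\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $[Z]=a\lambda_1^c$, and $a\neq0$ by Proposition \ref{prop:class}. Write $\Sigma_g=Y\bs X_1\bs\cdots\bs X_c$, with each $X_i$ of genus $3$ and attached to $Y$. Choose $\zeta_i\in H_2(G_{X_i},\RR)$ with $\langle\lambda_1,\zeta_i\rangle=1$. Put $K=\prod_iG_{X_i}$ and $K_i=\prod_{j\neq i}G_{X_j}$. Evaluating $z$ on $\zeta_1\times\dots\times\zeta_c$ gives a finitely supported function $f$ on $K\backslash\Omega$, with sum $a\,c!\neq0$.

Evaluating only on the $\zeta_j$ with $j\neq i$ gives a class in $H^2(G_{Y\bs X_i},\ell^1(K_i\backslash\Omega))$. By Theorem \ref{D} with $k=2$, and since the stable $H^2$ is spanned by $\lambda_1$, this class is $\lambda_1\otimes f_i$ with $f_i$ invariant. The function $f$ is obtained by summing $f_i$ over the orbits of $G_{X_i}$. So $f$ and $f_i$ have the same support in $\Omega$. This support is invariant under all the groups $G_{Y\bs X_i}$, which generate $G_g$. Hence it is all of $\Omega$, and $K$ has finitely many orbits.

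Let $H_1,H_2,H_3$ be the groups of three disjoint subchains of genus $\lfloor g/3\rfloor\geq3c$. Each contains a conjugate of $K$, so has finitely many orbits. A finite-index subgroup $H\subset H_3$ preserves all orbits of $H_1$ and $H_2$. Given $x,y\in H$ and $\omega\in\Omega$, write $x\omega=h_1\omega$ and $y\omega=h_2\omega$ with $h_i\in H_i$. Then
\[
xy\omega=h_2h_1\omega=h_1h_2\omega=yx\omega .
\]
So $H$ acts through an abelian group. This group is finite, because $H$ has property (T) by Proposition \ref{prop:gap}. The finitely many orbits of $H_3$ are therefore finite, and so is $\Omega$.
\end{proof}

We leave two questions open.
\begin{itemize}
\item[(1)] Does Theorem \ref{A} hold in a linear range? In large genus the best possible statement would cover all subvarieties of dimension at least $2g$.
\item[(2)] Does some $\calM_g(\Gamma)$ contain a curve that is absolutely irreducible but not universally irreducible?
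\end{itemize}

\end{document}
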